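\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fr}{\mathfrak r}
\newcommand{\tG}{\tilde G}
\newcommand{\qed}{\hfill$\Box$}
\newcommand{\step}[1]{\medskip\noindent{\it #1}\ }
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Realization of Connected Complex Lie Groups
\medskip\\
on Compact Complex Manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}\small\sl
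We prove that every connected complex Lie group is isomorphic to the identity component of the holomorphic automorphism group of a compact complex manifold. The manifold can be chosen so that all isotropy subgroups are discrete. In particular, every finite-dimensional complex Lie algebra is the algebra of all holomorphic vector fields on some compact complex manifold. This gives the converse to the Bochner--Montgomery theorem for identity components, which was known for algebraic groups by the work of Brion.
\end{quotation}

\thispagestyle{empty}
\pagestyle{myheadings}
\markboth{Realization of Complex Lie Groups}{Realization of Complex Lie Groups}
\setcounter{section}{-1}

\section{Introduction}

Let $X$ be a connected compact complex manifold and $\Aut(X)$ its group of holomorphic automorphisms, with the compact-open topology. By a theorem of Bochner and Montgomery \cite{BM}, $\Aut(X)$ is a complex Lie group acting holomorphically on $X$, and its Lie algebra consists of all holomorphic vector fields on $X$. We write $\Aut^0(X)$ for the identity component, and call a connected complex Lie group {\it realizable} if it is isomorphic, as a complex Lie group, to $\Aut^0(X)$ for some such $X$. Our subject is the converse problem: which groups are realizable?

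Problems of this kind have a long history for Kobayashi-hyperbolic manifolds, whose automorphism groups are real Lie groups acting properly. Every compact Lie group is the automorphism group of a strongly pseudoconvex bounded domain (see \cite{BD}, \cite{SZ}). Every connected real Lie group is the automorphism group of a complete hyperbolic Stein manifold (see \cite{Wi}, \cite{Kan}, and \cite{ST} for the case of bounded domains). These constructions remove unwanted automorphisms by a suitable choice of the boundary, so they do not carry over to compact manifolds.

In the compact case the strongest general result known to us is due to Brion \cite{Br}: every connected {\it algebraic} group over $\CC$ is isomorphic to $\Aut^0(X)$ for a smooth projective variety $X$. Florence \cite{Fl} later realized every linear algebraic group, connected or not, as a full automorphism group. There are also special non-algebraic examples, such as complex tori and the groups of compact parallelizable manifolds (see \cite{Wa}, \cite{N}); the latter groups are all unimodular. We know of no earlier solution of the general problem, even at the level of Lie algebras.

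One cannot go far beyond algebraic groups while keeping $X$ K\"ahler. Indeed, in that case $\Aut^0(X)$ is an extension of a compact complex torus by a connected linear algebraic group (see \cite{Fu}, \cite{Li}). Two examples show what else can happen. The first is the group
\begin{equation}
\CC\ltimes\CC^2,\qquad t\cdot(z_1,z_2)=\bigl(e^tz_1,\,e^{\sqrt2\,t}z_2\bigr).\label{ex1}
\end{equation}
It is simply-connected and its Lie algebra is not algebraic, so it is not realized on any K\"ahler manifold. It is not unimodular either. The second example is
\begin{equation}
\mathrm{Heis}_3(\CC)/\Pi,\label{ex2}
\end{equation}
where $\mathrm{Heis}_3(\CC)$ is the group of upper unitriangular $3\times3$-matrices and $\Pi$ is a non-trivial discrete subgroup of its center. This group has no faithful linear representation. If $\Pi$ is a generic lattice, it is not obvious that it acts effectively on any compact complex manifold at all.

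We show that there are in fact no restrictions: {\it every connected complex Lie group is realizable} (see Theorem \ref{main} in Section \ref{general}).

Part of our argument resembles the method by which Isaev \cite{I} classified proper holomorphic actions of high-dimensional groups. There a group is recovered from its algebra of fundamental vector fields. A compact isotropy subgroup forces these fields to have a very simple form near its fixed point, and the superfluous terms are then eliminated one after another. Here the aim is to prescribe the group. The fixed point corresponds to the zero section of a flat bundle of complex tori, and compactness of the isotropy subgroup to compactness of the fibers. The superfluous terms are eliminated by requiring the vector fields to be tangent to two sections.

The new element is the choice of the second section. The orbits of a non-algebraic group need not be cut out by meromorphic functions on a compact manifold. They may, however, be cut out by {\it multivalued} holomorphic functions. We observe that if all the branches of such a function generate a finitely generated additive group, then the function defines a single-valued section of a flat torus bundle. This leads to a criterion for realizability (Theorem \ref{crit} in Section \ref{integral}). In Section \ref{general} we verify the criterion for an arbitrary group. In Section \ref{circle} we use the central circle of the isotropy subgroup, as in \cite{I}, to show that for groups such as (\ref{ex2}) nowhere vanishing vector fields are unavoidable.

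Several of our tools have appeared before. Blowing up invariant subvarieties in order to reduce the automorphism group is the method of \cite{Br}. Arithmetic lattices were used in \cite{SW} to produce compact non-K\"ahler manifolds with many vector fields. Lattices containing the logarithm of an algebraic unit occur in \cite{N}. The twist by a character in Step 4 of Section \ref{general} comes from the theory of observable subgroups \cite{BHM}.

\section{The case of a group with integral invariants}\label{integral}

Let a group $\Gamma$ act on the right on a set $\Omega$. For a function $f:\Omega\to\CC$ put $(\gamma f)(x):=f(x\gamma)$. We call $f$ {\it $\Gamma$-integral} if the functions $\gamma f$, $\gamma\in\Gamma$, generate a finitely generated additive group.

The $\Gamma$-integral functions form a $\CC$-algebra. Indeed, suppose that the translates of $f$ and $f'$ lie in finitely generated groups $\mathcal L$ and $\mathcal L'$, and let $c\in\CC$. Then the translates of $cf$, $f+f'$, $ff'$ lie, respectively, in $c\mathcal L$, in $\mathcal L+\mathcal L'$, and in the group generated by the products of elements of $\mathcal L$ and $\mathcal L'$. These three groups are finitely generated.

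Our criterion for realizability is as follows.

\begin{theorem}\label{crit}\sl
Let a discrete group $\Gamma$ act on the right on a connected complex manifold $\Omega$, freely and properly, by holomorphic transformations, with compact quotient. Let a connected complex Lie group $\tG$ act on $\Omega$ on the left, holomorphically and freely, commuting with $\Gamma$. Assume that there are $\tG$-invariant $\Gamma$-integral holomorphic functions $f_1,\dots,f_m$ on $\Omega$ and a point $x_0\in\Omega$ such that
\begin{equation}
\bigcap_{j=1}^m\ker df_j(x_0)=T_{x_0}(\tG x_0).\label{cut}
\end{equation}
Let $A$ be a finitely generated abelian group on which $\Gamma$ acts by automorphisms. Denote by $\Pi_A$ the set of all $g\in\tG$ for which there is $\gamma\in\Gamma$, acting trivially on $A$, with $gx=x\gamma$ for all $x\in\Omega$.

Then $\Pi_A$ is a discrete central subgroup of $\tG$, and there is a connected compact complex manifold $X$ with $\Aut^0(X)\simeq\tG/\Pi_A$. All isotropy subgroups of the action of $\Aut^0(X)$ on $X$ are discrete.
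\end{theorem}

\noindent{\bf Proof:} We first replace $A$ by a free abelian group. Let $A_t$ be the torsion subgroup of $A$ and $k$ its order. Since $A_t\cap kA=0$, an automorphism of $A$ that induces the identity on both $A/A_t$ and $A/kA$ is the identity. Hence an element of $\Gamma$ acts trivially on $A$ if and only if it acts trivially on
$$
L_0:=A/A_t\oplus\ZZ[A/kA],
$$
where the second summand is the free abelian group on the finite set $A/kA$.

Next, let $\mathcal L$ be the additive group generated by all the functions $\gamma f_j$. It is finitely generated and torsion-free, it is $\Gamma$-stable, and it consists of $\tG$-invariant holomorphic functions. Let $L_1:=\Hom(\mathcal L,\ZZ)$, with the contragredient action of $\Gamma$, and define
$$
F_1:\Omega\to L_1\otimes\CC=\Hom(\mathcal L,\CC),\qquad F_1(x)(f):=f(x).
$$
Put $L:=L_1\oplus L_0\oplus\ZZ^2$, with the trivial action on $\ZZ^2$, and let $\rho:\Gamma\to GL(L)$ be the resulting representation. The holomorphic map
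$$
F:=\bigl(F_1,\,0,\,(1/2,0)\bigr):\ \Omega\to L\otimes\CC
$$
satisfies
\begin{equation}
F(gx\gamma)=\rho(\gamma)^{-1}F(x),\qquad g\in\tG,\ \gamma\in\Gamma.\label{equiv}
\end{equation}

Consider the compact complex torus $T:=(L\otimes\CC)/(L+iL)$. The group $\Gamma$ acts on $\Omega\times T$ by $(x,y)\gamma:=(x\gamma,\rho(\gamma)^{-1}y)$. The quotient $Y$ is a connected compact complex manifold fibered over $B:=\Omega/\Gamma$. By (\ref{equiv}), the graphs of the maps $0$ and $F$ from $\Omega$ to $T$ descend to sections $\Sigma_0,\Sigma_1\subset Y$. Because of the summand $\ZZ^2$, these sections are disjoint and have codimension at least 2. We define $X$ to be the blow-up of $Y$ along $\Sigma_0\cup\Sigma_1$.

The action $g(x,y):=(gx,y)$ of $\tG$ descends to $Y$ and preserves $\Sigma_0$ and $\Sigma_1$, so it lifts to $X$. Let $\xi_1,\dots,\xi_d$ be the fundamental vector fields on $\Omega$ of a basis of the Lie algebra of $\tG$. They are $\Gamma$-invariant and linearly independent at every point. Since the projection $X\to B$ is equivariant, the corresponding vector fields on $X$ are also linearly independent at every point.

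We claim that they span the space of all holomorphic vector fields on $X$. By Hartogs' theorem, every such field comes from a holomorphic vector field $\eta$ on $Y$. A vector field lifts to the blow-up only if it is tangent to the center, so $\eta$ is tangent to $\Sigma_0$ and $\Sigma_1$. Pull $\eta$ back to $\Omega\times T$. Its restriction to $\{x\}\times T$ is a holomorphic map from the compact manifold $T$ to the vector space $T_x(\Omega)\oplus(L\otimes\CC)$, and is therefore constant. Thus
$$
\eta(x,y)=(\xi(x),v(x)),
$$
where $\xi$ is a $\Gamma$-invariant holomorphic vector field on $\Omega$ and $v:\Omega\to L\otimes\CC$ is holomorphic. Tangency to $\Sigma_0$ gives $v=0$. Tangency to $\Sigma_1$ then gives $dF(\xi)=0$.

At every point the kernel of $dF$ contains the span of $\xi_1,\dots,\xi_d$. By (\ref{cut}) the two spaces coincide at $x_0$, hence near $x_0$. It follows that $\xi\wedge\xi_1\wedge\dots\wedge\xi_d$ vanishes near $x_0$, and so everywhere. Therefore $\xi=\sum_jc_j\xi_j$ for uniquely determined holomorphic functions $c_j$. These functions are $\Gamma$-invariant, and they are constant since $B$ is compact. This proves the claim.

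Thus the homomorphism $\tG\to\Aut^0(X)$ is bijective on Lie algebras. It is therefore surjective with discrete central kernel, and all isotropy subgroups are discrete.

It remains to find the kernel. An element $g\in\tG$ acts trivially on $B$ if and only if $gx=x\gamma$ for all $x$, with $\gamma\in\Gamma$ independent of $x$; here we use that $\Omega\to B$ is a covering and $\Omega$ is connected. Such an element acts on the fibers of $Y\to B$ by $\rho(\gamma)$. For $f\in\mathcal L$ we have $f(x\gamma)=f(gx)=f(x)$, so $\gamma$ acts trivially on $L_1$. Hence $g$ acts trivially on $Y$, or equivalently on $X$, if and only if $\gamma$ acts trivially on $L_0$. This is the condition $g\in\Pi_A$.\qed

\section{The case of an arbitrary group}\label{general}

We now come to the main result.

\begin{theorem}\label{main}\sl
For every connected complex Lie group $G$ there is a connected compact complex manifold $X$ such that $\Aut^0(X)$ is isomorphic to $G$ as a complex Lie group and acts on $X$ with discrete isotropy subgroups. In particular, every finite-dimensional complex Lie algebra is isomorphic to the algebra of all holomorphic vector fields on a compact complex manifold.
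\end{theorem}

The proof relies on the following classical facts. All algebraic groups are linear and defined over $\CC$.

\begin{itemize}
\item[(a)] Every complex Lie algebra has a faithful finite-dimensional representation in which its center acts by nilpotent operators (Ado's theorem; see \cite{Bou}, Chapter I, \S7.3).

\item[(b)] If $V$ is a closed normal subgroup of an algebraic group $K$ and is isomorphic to a vector group, then $K\to K/V$ has a regular section. Indeed, it is a principal $V$-bundle over an affine variety, and $H^1(K/V,\mathcal O)=0$.

\item[(c)] Every Zariski closed subgroup of an algebraic group is the stabilizer of a line in a finite-dimensional rational representation (Chevalley's theorem; see \cite{Bor}, 5.1).

\item[(d)] If $K$ is the Zariski closure of a connected complex Lie subgroup with Lie algebra $\fg$ in an algebraic group, and $\fk$ is the Lie algebra of $K$, then $[\fk,\fk]=[\fg,\fg]$ (see \cite{Bor}, 7.9). The group $K/[K,K]$ is the product of a vector group and an algebraic torus.

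\item[(e)] For every $n\ge2$ the matrix algebra $M_n(\CC)$ has a unital subring $\mathcal O_n$, which is a lattice in $M_n(\CC)$, such that
$$
\Gamma_n:=\mathcal O_n\cap SL_n(\CC)
$$
is a discrete cocompact subgroup of $SL_n(\CC)$. One takes for $\mathcal O_n$ an order in a central division algebra of degree $n$ over $\QQ(i)$, and applies the compactness criterion for anisotropic groups (see \cite{PR}, Theorem 4.12). Since $\Gamma_n$ embeds in $GL_{2n^2}(\ZZ)$, it has a torsion-free subgroup $\Gamma_n'$ of finite index.
\end{itemize}

\noindent{\bf Proof of Theorem \ref{main}:} The trivial group is realized by a curve of genus 2, so we assume that $\dim G>0$. Write $G=\tG/\Pi$, where $\tG$ is simply-connected and $\Pi$ is a discrete subgroup of the center $Z$ of $\tG$. Let $\fg$ be the Lie algebra of $G$ and $\fa$ the center of $\fg$. The identity component of $Z$ is simply-connected, being a closed connected normal subgroup of $\tG$, and we identify it with $\fa$ by means of the exponential map. We will construct data as in Theorem \ref{crit} with $\Pi_A=\Pi$.

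\step{Step 1. The center of $\tG$.}
Let $R$ be the radical of $\tG$, and $\pi:\tG\to S:=\tG/R$ the projection. The group $S$ is semisimple, so its center $Z(S)$ is finite. Choose a composition series $\fg=\fg_0\supset\dots\supset\fg_s=0$ of the adjoint representation. Since $\tG$ is simply-connected, there are holomorphic homomorphisms $\alpha_j:\tG\to\CC$ with
$$
e^{\alpha_j(g)}=\det\bigl(\Ad g\,|\,\fg_{j-1}/\fg_j\bigr),\qquad j=1,\dots,s.
$$
Put $\alpha:=(\alpha_1,\dots,\alpha_s)$. We claim that
\begin{equation}
\alpha(Z)\subset(2\pi i\ZZ)^s,\qquad Z\cap\ker\alpha\cap\ker\pi=\fa.\label{center}
\end{equation}
The first assertion is clear, and so is the inclusion $\supset$ in the second. The group $R_0:=R\cap\ker\alpha$ is connected, because $R/R_0\simeq\alpha(R)$ is a vector space. By Lie's theorem the Lie algebra of $R$ acts on each $\fg_{j-1}/\fg_j$ by scalars, so the Lie algebra of $R_0$ consists of ad-nilpotent elements. Thus $R_0$ is nilpotent, and each of its elements has the form $\exp x$ with $\ad x$ nilpotent. If $\exp x\in Z$, then $e^{\ad x}=\mathrm{id}$, whence $x\in\fa$. This proves (\ref{center}).

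By (\ref{center}), the group $Z/\fa$ embeds in $(2\pi i\ZZ)^s\times Z(S)$. In particular, $Z/\fa$ and $\Pi$ are finitely generated.

There is a homomorphism $p:Z\to\fa$ such that
\begin{equation}
p|_{\fa}=\mathrm{id},\qquad p(\Pi)\ \hbox{is discrete}.\label{retr}
\end{equation}
Indeed, the $\QQ$-span of $\Pi\cap\fa$ in $\fa$ is divisible, so the inclusion of $\Pi\cap\fa$ into this span extends to $\Pi$. The image of $\Pi$ is finitely generated, hence lies in $\frac1k(\Pi\cap\fa)$ for some $k$ and is discrete. Together with the identity map of $\fa$, this defines $p$ on $\Pi\cdot\fa$. It extends to $Z$ because $\fa$ is divisible.

Let $D:=\ker p$, so that $Z=\fa\times D$. Write $D$ as the product of a finite group $D_t$ and a free abelian group with basis $d_1,\dots,d_b$. By (\ref{center}), the vectors $\alpha(d_j)\in(2\pi i\ZZ)^s$ are linearly independent over $\ZZ$, hence over $\CC$. Taking linear combinations of the $\alpha_j$, we obtain holomorphic homomorphisms $\ell_1,\dots,\ell_b:\tG\to\CC$ that vanish on $\fa\times D_t$ and satisfy $\ell_j(d_k)=\delta_{jk}$.

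\step{Step 2. An affine action in which the center acts by translations.}
We first construct a holomorphic map $f:\tG\to\fa$ whose left translates span a finite-dimensional space and which satisfies
\begin{equation}
f(gz)=f(g)+p(z),\qquad g\in\tG,\ z\in Z.\label{fz}
\end{equation}

Integrate the representation given by (a), and let $K_0$ be the Zariski closure of the image of $\tG$. Then $\fa$ is mapped isomorphically onto a closed central vector subgroup of $K_0$. By (b) there is a regular map $f_0:K_0\to\fa$ with $f_0(ka)=f_0(k)+a$ for $a\in\fa$. Let $\mathcal R$ be a finite-dimensional space of regular functions on $K_0$ that is invariant under left and right translations and contains the constants and the components of $f_0$. We regard its elements as functions on $\tG$.

For $z\in Z$ put $(T_zu)(g):=u(gz)$. The operators $T_z$ commute with all translations. Decompose $\mathcal R$ into the joint generalized eigenspaces of the operators $T_d$, $d\in D$, and let $\mathcal R_1$ be the summand on which they are all unipotent. Each summand is invariant under translations, and $\mathcal R_1$ contains the constants. Therefore the component $f_1\in\mathcal R_1\otimes\fa$ of $f_0$ satisfies $T_af_1=f_1+a$ for $a\in\fa$.

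The finite group $D_t$ acts trivially on $\mathcal R_1$. Further, on $\mathcal R_1$ we have $T_{d_j}=\exp\nu_j$, where the $\nu_j$ are commuting nilpotent operators that commute with translations and annihilate the constants. Set
$$
u_g:=\exp\Bigl(-\sum_{j=1}^b\ell_j(g)\nu_j\Bigr)f_1,\qquad f(g):=u_g(g).
$$
The components of $f$ are finite sums of products of elements of $\mathcal R_1$ with polynomials in the $\ell_j$, so the left translates of $f$ span a finite-dimensional space. We have $f(gz)=(T_zu_{gz})(g)$, and
$$
T_du_{gd}=u_g\quad(d\in D),\qquad T_au_{ga}=u_g+a\quad(a\in\fa).
$$
This proves (\ref{fz}).

For $g\in\tG$ let $\delta_g(g'):=f(gg')-f(g')$. Then
\begin{equation}
\delta_{g_1g_2}(g')=\delta_{g_1}(g_2g')+\delta_{g_2}(g').\label{cocycle}
\end{equation}
Let $U$ be the span of the constants and of the components of all the maps $\delta_g$. It is finite-dimensional, and it is invariant under left translations by (\ref{cocycle}). By (\ref{fz}), its elements are $Z$-invariant. On the affine space $W:=\{m\in U^*:m(1)=1\}$ define
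$$
a_g(m)(u):=m\bigl(u(g\,\cdot)\bigr),\qquad v_g(m):=m(\delta_g)\in\fa.
$$
By (\ref{cocycle}), the formula
$$
(m,y)\mapsto\bigl(a_g(m),\,y+v_g(m)\bigr)
$$
defines a holomorphic action of $\tG$ on $W\times\fa$ by complex-affine maps. By (\ref{fz}), an element $z\in Z$ acts as the translation $(m,y)\mapsto(m,y+p(z))$.

Choose an origin in $W$ and write $a_g(m)=h'_gm+w'_g$. Identify $W\oplus\fg\oplus\CC$ with $\CC^n$, where $n\ge2$, and put
$$
h_g:=h'_g\oplus\Ad g\oplus(\det h'_g\cdot\det\Ad g)^{-1}\in SL_n(\CC).
$$
Let $M:=M_n(\CC)$, and let $w_g\in M$ be the matrix whose first column is $(w_g',0,0)$ and whose other columns are zero. We regard $v_g$ as a function on $M$ by evaluating it at the $W$-component of the first column.

Now let $N$ be the group of all transformations of $M\times\fa$ of the form
\begin{equation}
(m,y)\mapsto\bigl(hm+w,\ y+v(m)\bigr),\qquad h\in SL_n(\CC),\ w\in M,\ v\in\mathcal V,\label{groupN}
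\end{equation}
where $\mathcal V$ is the space of all {\it real}-affine maps $M\to\fa$. The group law is
\begin{equation}
(h,w,v)(h',w',v')=\bigl(hh',\ hw'+w,\ v'+v\circ a'\bigr),\quad a'(m):=h'm+w'.\label{law}
\end{equation}
We identify $\fa$ with the central subgroup of $N$ given by $h=\mathrm{id}$, $w=0$, $v=\mathrm{const}$. The complex structure of $\fa$ makes $\mathcal V$ a complex vector space, so $N=SL_n(\CC)\times M\times\mathcal V$ is a complex manifold. In general $N$ is only a real Lie group, but (\ref{law}) shows that all its {\it right} translations are holomorphic.

We have $\mathcal V=\mathcal V^+\oplus\mathcal V^-$, where $\mathcal V^+$ consists of the complex-affine maps and $\mathcal V^-$ of the antilinear maps. The condition $v\in\mathcal V^+$ defines a subgroup $H\subset N$, which is a complex algebraic group. As a complex manifold,
\begin{equation}
N=H\times\mathcal V^-,\label{split}
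\end{equation}
and by (\ref{law}) left translations by elements of $H$ act only on the first factor. We have obtained a holomorphic homomorphism
$$
\Phi:\tG\to H,\qquad\Phi(g):=(h_g,w_g,v_g).
$$
It satisfies $\Phi(z)=p(z)\in\fa$ for $z\in Z$. Also $\ker\Phi\subset Z$, since $h_g$ contains the block $\Ad g$.

\step{Step 3. The manifold $\Omega$ and the group $\Gamma$.}
Choose non-trivial irreducible representations of $S$, of dimensions $n_1,\dots,n_l$, whose sum is faithful (if $S$ is trivial, then $l=0$). They give a homomorphism
$$
\sigma:\tG\to S':=SL_{n_1}(\CC)\times\dots\times SL_{n_l}(\CC)
$$
with kernel $R$. By Schur's lemma, $\sigma(Z)$ lies in the finite center $Z(S')$. Let $q$ be the order of $Z(S')$.

Let $K_1$ be the Zariski closure of $(\sigma,\Phi)(\tG)$ in $S'\times H$, and let $\chi_1,\dots,\chi_r$ generate the group of rational characters of $K_1$. Define holomorphic homomorphisms $\tau_j:\tG\to\CC$ by $e^{\tau_j}=\chi_j\circ(\sigma,\Phi)$, and put $\tau:=(\tau_1,\dots,\tau_r)$. For $z\in Z$ the element $(\sigma,\Phi)(z^q)$ is unipotent, so
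\begin{equation}
\tau(Z)\subset\Bigl(\frac{2\pi i}{q}\,\ZZ\Bigr)^r.\label{tauZ}
\end{equation}
The subspaces $\fg_j\subset\CC^n$ are $K_1$-invariant. Hence each $e^{\alpha_j}$ comes from a rational character of $K_1$, and each $\alpha_j$ is an integral linear combination of $\tau_1,\dots,\tau_r$.

The homomorphism
$$
\Psi:=(\tau,\sigma,\Phi):\ \tG\to\CC^r\times S'\times H
$$
is injective. Indeed, an element of its kernel lies in $Z\cap\ker\alpha\cap\ker\pi$. This group is $\fa$ by (\ref{center}), and $\Phi$ is injective on $\fa$ by (\ref{retr}).

Set
$$
\Omega:=\CC^r\times S'\times N.
$$
This is a connected real Lie group and a complex manifold, and its right translations are holomorphic. We let $g\in\tG$ act on $\Omega$ by left multiplication by $\Psi(g)$. This action is free, it is holomorphic by (\ref{split}), and it commutes with right translations.

Using (\ref{retr}), choose a lattice $\Lambda\subset\fa$ containing $p(\Pi)$. In the notation of (e), put
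\begin{align*}
\Delta&:=\ZZ\log(1+\sqrt2)+\frac{2\pi i}{q}\,\ZZ,\\
\Gamma'&:=\Gamma'_{n_1}\times\dots\times\Gamma'_{n_l},\\
\Gamma_N&:=\{(h,w,v)\in N:\ h\in\Gamma_n,\ w\in\mathcal O_n,\ v(\mathcal O_n)\subset\Lambda\}.
\end{align*}
Since $\Gamma'$ is torsion-free, the product $\Gamma'\cdot Z(S')$ is direct. By (\ref{law}), $\Gamma_N$ is a subgroup of $N$. It is discrete and cocompact, because $N$ is an iterated semidirect product of $SL_n(\CC)$, $M$, $\mathcal V$, and the three conditions above define a discrete cocompact subgroup in each of these groups. Hence
$$
\Gamma:=\Delta^r\times\bigl(\Gamma'\times Z(S')\bigr)\times\Gamma_N
$$
is a discrete cocompact subgroup of $\Omega$. It acts by right translations, freely, properly and holomorphically.

The following functions on $\Omega$ are $\Gamma$-integral.

\begin{itemize}
\item[(i)] The coordinates $t_j$ on $\CC^r$. Their translates lie in $\ZZ t_j+\Delta$.

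\item[(ii)] The functions $e^{\pm t_j}$. Since $1+\sqrt2$ is a unit, their translates lie in $\ZZ[\sqrt2,e^{2\pi i/q}]\,e^{\pm t_j}$.

\item[(iii)] The matrix entries on $S'$. Indeed, the entries of all elements of $\Gamma'\times Z(S')$ lie in a single finitely generated additive subgroup of $\CC$.

\item[(iv)] The entries of $h$ and $w$, and all complex-linear functions of $v$, where $(h,w,v)\in N$. To see this, extend the affine action (\ref{groupN}) to a real-linear action on $M\times\fa\times\RR$. In a basis of the lattice $\mathcal O_n\times\Lambda\times\ZZ$, the elements of $\Gamma_N$ have integer matrices. Hence the matrix entries of this real representation are $\Gamma$-integral, and the functions in question are complex linear combinations of them.
\end{itemize}

\step{Step 4. Invariant functions.}
Consider the algebraic group $P:=\CC^r\times(\CC^*)^r\times S'\times H$, and denote by $t_j$ and $s_j$ the coordinates on its first two factors. Let
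$$
\iota:\CC^r\times S'\times H\to P,\qquad\iota(t,x,x'):=(t,e^{t_1},\dots,e^{t_r},x,x').
$$
This is an injective holomorphic homomorphism. Let $K$ be the Zariski closure of $\iota\Psi(\tG)$ in $P$ and $\fk$ its Lie algebra. We identify $\fg$ with its image in $\fk$.

The rational characters of $K$ are generated by the restrictions of $s_1,\dots,s_r$. Indeed, the projection $K\to K_1$ is surjective. On $K$ the function $s_j$ equals the pull-back of $\chi_j$, since this is so on a Zariski dense subgroup. Therefore the kernel of $K\to K_1$ lies in the factor $\CC^r$ and is unipotent. Consequently every rational character of $K$ comes from $K_1$.

Next we show that
\begin{equation}
\fg=\{y\in\fk:\ dt_j(y)=ds_j(y),\ j=1,\dots,r\},\label{hull}
\end{equation}
where the differentials are taken at the identity. The inclusion $\subset$ is clear. By (d) we can write $\fk/[\fk,\fk]=\mathfrak u\oplus\mathfrak t$, where $\mathfrak u$ and $\mathfrak t$ are the Lie algebras of the vector part and the torus part of $K/[K,K]$. The forms $dt_j$ and $ds_j$ vanish on $[\fk,\fk]$. The $dt_j$ also vanish on $\mathfrak t$. The $ds_j$ vanish on $\mathfrak u$, and they span $\mathfrak t^*$ by the preceding paragraph. The image of $\fg$ in $\mathfrak u$ is a Zariski dense linear subspace, hence all of $\mathfrak u$.

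Let $y$ belong to the right-hand side of (\ref{hull}). Subtracting an element of $\fg$, we may assume that its $\mathfrak u$-component is zero. Then $ds_j(y)=dt_j(y)=0$ for all $j$, so its $\mathfrak t$-component is zero as well. Thus $y\in[\fk,\fk]=[\fg,\fg]\subset\fg$, and (\ref{hull}) follows.

By (c) there are a rational $P$-module $E$ and a non-zero vector $\varepsilon\in E$ such that $K$ is the stabilizer of the line $\CC\varepsilon$. The character by which $K$ acts on this line is a monomial in the $s_j$, so it extends to $P$. After tensoring $E$ with the inverse of the extension, $K$ becomes the stabilizer of the vector $\varepsilon$ itself. The components of the map $x\mapsto x^{-1}\varepsilon$ are regular functions on $P$ invariant under left translations by $K$. The common kernel of their differentials at the identity is $\{y:y\varepsilon=0\}=\fk$.

By (\ref{split}) we have $\Omega=(\CC^r\times S'\times H)\times\mathcal V^-$. Let $f_1,\dots,f_m$ be the compositions of the above components with $\iota$, together with a system of complex-linear coordinates on $\mathcal V^-$. These functions on $\Omega$ are holomorphic and $\tG$-invariant. They are polynomials in the functions (i)--(iv), hence $\Gamma$-integral. At the identity of $\Omega$, the common kernel of their differentials consists of those $y$ in the Lie algebra of $\CC^r\times S'\times H$ for which $d\iota(y)\in\fk$. By (\ref{hull}) this space is $d\Psi(\fg)$. Thus (\ref{cut}) holds with $x_0$ the identity of $\Omega$.

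\step{Step 5. The kernel.}
The finitely generated group
$$
C:=\Delta^r\times Z(S')\times\Lambda\subset\Gamma
$$
is central in $\Omega$. By (\ref{tauZ}) and the choice of $\Lambda$ it contains $\Psi(\Pi)$. Let $Q:=C/\Psi(\Pi)$, written additively, and denote the class of $c\in C$ by $[c]$. An element
$$
\gamma=\bigl(\delta,(\gamma',\zeta),(h,w,v)\bigr)\in\Gamma
$$
acts on $\mathcal O_n\times Q$ by
$$
(m,y)\mapsto\bigl(hm+w,\ y+[(\delta,\zeta,v(m))]\bigr).
$$
By (\ref{law}) this is an action of $\Gamma$ by affine maps. It therefore extends to an action by automorphisms on the finitely generated abelian group $A:=\mathcal O_n\times Q\times\ZZ$, in which $\mathcal O_n\times Q$ is the coset with last coordinate 1. An element $c\in C$ acts on $\mathcal O_n\times Q$ as the translation by $[c]$. Hence $c$ acts trivially on $A$ if and only if $c\in\Psi(\Pi)$.

It follows at once that $\Pi\subset\Pi_A$. Conversely, let $g\in\Pi_A$, so that $\Psi(g)x=x\gamma$ for all $x\in\Omega$ and some $\gamma\in\Gamma$ acting trivially on $A$. Then $\gamma=\Psi(g)$, and this element is central in $\Omega$. Since $\Psi$ is injective, $g\in Z$. Therefore
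$$
\gamma=(\tau(g),\sigma(g),p(g))\in\Gamma\cap\bigl(\CC^r\times Z(S')\times\fa\bigr)=C.
$$
As $\gamma$ acts trivially on $A$, it lies in $\Psi(\Pi)$, and so $g\in\Pi$.

Thus $\Pi_A=\Pi$, and Theorem \ref{crit} yields a manifold $X$ with $\Aut^0(X)\simeq G$ and discrete isotropy subgroups. The statement about Lie algebras follows from Lie's third theorem.\qed

\section{The case of a central circle}\label{circle}

On the manifolds constructed above, no non-zero holomorphic vector field has a zero. For some groups this behavior is partly forced.

\begin{theorem}\label{nofix}\sl
Let a connected complex Lie group $G$ act holomorphically and effectively on a connected compact complex manifold $X$, and let $\fr$ be the radical of its Lie algebra $\fg$. Suppose that $Z_0\in[\fr,\fr]$ is central in $\fg$ and that $\exp(\RR Z_0)$ is a circle. Then the fundamental vector field of $Z_0$ vanishes nowhere. In particular, the Euler characteristic of $X$ is zero.
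\end{theorem}

\noindent{\bf Proof:} Normalize $Z_0$ so that $t\mapsto\exp(tZ_0)$ has period $2\pi$, and suppose that the circle has a fixed point. By Bochner's linearization theorem \cite{Bo}, its fixed point set is a compact complex submanifold, and its isotropy representation at every fixed point is faithful. Let $\Sigma$ be a component of this submanifold. It is $G$-invariant, since the circle is central and $G$ is connected.

The restriction of the tangent bundle of $X$ to $\Sigma$ splits into $G$-invariant subbundles $E_k$, $k\in\ZZ$, where $\exp(tZ_0)$ acts on $E_k$ as multiplication by $e^{ikt}$. By faithfulness, $E_k\ne0$ for some $k\ne0$. Put $\kappa:=k\cdot\operatorname{rank}E_k$. Since the action is holomorphic, $\exp(\zeta Z_0)$ acts on the line bundle $\det E_k$ as multiplication by $e^{i\kappa\zeta}$ for every $\zeta\in\CC$.

Fix a Hermitian metric on $\det E_k$. For $g\in G$ and $x\in\Sigma$, put $c(g,x):=\log(|gu|/|u|)$, where $u$ is any non-zero vector in the fiber over $x$. Then
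$$
c(g_1g_2,x)=c(g_1,g_2x)+c(g_2,x).
$$
The radical $R$ of $G$ is solvable, hence amenable, so there is an $R$-invariant probability measure $\mu$ on $\Sigma$. Therefore
$$
\varphi(g):=\int_\Sigma c(g,x)\,d\mu(x)
$$
is a continuous homomorphism from $R$ to $\RR$. Its differential vanishes on $[\fr,\fr]$, which is a complex subspace and so contains $iZ_0$. On the other hand, $\varphi(\exp(itZ_0))=-\kappa t$ for $t\in\RR$, and $\kappa\ne0$. This is a contradiction.\qed

\begin{remark}\rm
Theorem \ref{nofix} applies to all the groups (\ref{ex2}). Together with (\ref{ex1}), they show that the manifold in Theorem \ref{main} cannot in general be K\"ahler or have non-zero Euler characteristic. Our construction gives no useful bound for $\dim X$ and does not control the group $\Aut(X)/\Aut^0(X)$. In the projective category, passing to the identity component is necessary: by \cite{LM}, an abelian variety with infinitely many group automorphisms is not the full automorphism group of any smooth projective variety. We do not know whether every connected complex Lie group is the full automorphism group of a compact complex manifold.
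\end{remark}

\end{document}
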